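\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\heading}[1]{\bigskip\begin{flushleft}{\large{\bf #1}}\end{flushleft}\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large{\bf
$N_T = 8$, $D=2$ Hodge--type cohomological gauge theory
\\
\medskip\smallskip
with twelve off--shell supercharges}}
\\
\bigskip\bigskip
{\small{\bf Abstract}}
\end{center}

\begin{quotation}
\noindent{\small We show that twelve supercharges of the twisted Euclidean $N=16$, $D=2$ super Yang--Mills theory close off--shell with finitely many auxiliary fields and manifest $SU(4)$ symmetry, the transformations being formal power series in these fields. For every non--abelian gauge group twelve is the maximum.}
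\end{quotation}

\heading{1. Introduction}

The Euclidean $N=16$, $D=2$ super Yang--Mills theory (SYM) admits a twist with eight scalar supercharges and global symmetry $SU(4)$ \cite{BT}. Geyer and M\"ulsch \cite{GM,GM2} carried out this twist and found that the scalar supercharges $Q^\alpha$, $^\star Q^\alpha$ obey the Hodge--type algebra
\begin{equation}
\label{hodge}
\{Q^\alpha,Q^\beta\}=0,\qquad
\{Q^\alpha,{}^\star Q^\beta\}=-2\delta_G(M^{\alpha\beta}),\qquad
\{{}^\star Q^\alpha,{}^\star Q^\beta\}=0 .
\end{equation}
They proposed auxiliary fields for (\ref{hodge}) and left the eight vector supercharges $\bar Q_{\mu\alpha}$ on--shell.

How many supercharges of maximal SYM can be closed with finitely many auxiliary fields is an old question. The counting argument of Siegel and Ro\v cek \cite{SR} excludes a covariant solution for all sixteen. Berkovits \cite{Be} closed nine, using seven auxiliary bosons (see also \cite{Ev,BBBM}), and to our knowledge this number has not been exceeded. Nine is optimal for real supercharges within his ansatz; Hul\'{\i}k and Grassi \cite{HG} recently gave a new proof of this and also examined complex supercharges. Twelve supercharges close in $N=3$ harmonic superspace \cite{GIKOS}, but there the number of auxiliary fields is infinite.

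In this paper we determine the maximal number for the Euclidean theory, in which, as in \cite{GM2}, the spinors obey no reality condition. The answer is twelve. We close $Q^\alpha$, $^\star Q^\alpha$ and four of the vector supercharges, keeping $SU(4)$, the twisted rotations, the $\star$ operation and (\ref{hodge}). Then we prove, without assuming any global symmetry, that thirteen supercharges never close. Both results hold in every dimension $D\le10$. The action is polynomial. The twelve transformations are formal power series in the auxiliary fields, with a finite local expression at each order in the coupling constant. We make no claim about twelve real supercharges in Minkowski signature.

The construction relaxes some of the field equations and restores them by Lagrange multipliers. This idea comes from the relaxed hypermultiplet \cite{HST}; for a finite hypermultiplet system with indefinite action see \cite{Fa}. The description of SYM by Lie superalgebras and cyclic words is taken from Movshev and Schwarz \cite{MS}.

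In Sec.~2 we state the results and show that twelve supercharges treat six of the physical fields as Lagrange multipliers. In Sec.~3 we relax the corresponding constraints and obtain a finite off--shell multiplet. In Sec.~4 we construct the invariant action. In Sec.~5 we exclude a thirteenth supercharge.

\heading{2. Twisted theory and Lagrange multipliers}

We use complex ten--dimensional notation, with symmetric $16\times16$ matrices $\Gamma_m$. The bosons of \cite{GM} are collected into
\[
(X_1,X_2,X_3,X_4)=(\partial_1+A_1,\ \partial_2+A_2,\ V_2,\ V_1),\qquad
X_a\sim M^{\alpha\beta}\quad(a=5,\dots,10),
\]
and the fermions into a Weyl spinor $\Psi$. In $D$ dimensions, $D$ of the $X_m$ are covariant derivatives. The gauge group $\cal G$ is compact and connected, and $\langle\cdot,\cdot\rangle$ is the integrated trace. With $F_{mn}=[X_m,X_n]$, ${\cal E}=\Gamma_m[X_m,\Psi]$ and a commuting spinor $\ve$, the action and the supersymmetries are
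\begin{equation}
\label{ym}
S_{\rm YM}=\tfrac14\langle F_{mn},F_{mn}\rangle+\tfrac12\langle\Psi,{\cal E}\rangle,\qquad
Q_0X_m=\ve\Gamma_m\Psi,\qquad Q_0\Psi=-\tfrac12\Gamma_{mn}\ve\,F_{mn}.
\end{equation}
Put $v_m=\ve\Gamma_m\ve$ and $\omega=v_mX_m$. The Fierz identity gives the familiar relations $Q_0S_{\rm YM}=0$, $Q_0\omega=0$ and
\begin{equation}
\label{onshell}
Q_0^2X_m=[\omega,X_m],\qquad Q_0^2\Psi=[\omega,\Psi]+T{\cal E},\qquad
T=\ve\ve^{\sf T}-\tfrac12v_m\Gamma_m .
\end{equation}

Let $W$ be a complex linear space of parameters $\ve$. A {\it finite off--shell realization} of $W$ consists of the following data. There are finitely many extra fields $u$, of either statistics and in any representation of $\cal G$. The action is $S=S_{\rm YM}+\frac12(u,u)$, with a constant, even, non--degenerate, $\cal G$--invariant pairing. There is an odd, gauge covariant, translation invariant transformation $Q$, linear in $\ve\in W$, given by power series in $u$ whose terms are differential polynomials. We require:
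\begin{itemize}
\item[(i)] $QS=0$;
\item[(ii)] at $u=0$ the variations of $X_m$ and $\Psi$ are those of (\ref{ym});
\item[(iii)] $Q^2=\ad(\omega+\omega')$ on all fields, without use of field equations, where $\omega'$ is a covariant gauge parameter which vanishes at $u=0$.
\end{itemize}
Thus $Q^2$ is the usual translation plus a gauge transformation. Eliminating $u$ gives back SYM.

Under $Spin(6)\times Spin(4)=SL(4)\times SL(2)\times SL(2)'$ the spinor splits as $(4,2,1)\oplus(\bar4,1,2)$. The twisted rotations form a torus of $SL(2)'$, whose weight we call {\it spin}. The fields are
\[
\begin{array}{c|ccc}
\hbox{spin}&0&+1&-1\\ \hline
\hbox{bosons, dimension }1&X_a&q^i&\bar q_i\\
\hbox{fermions, dimension }3/2&\chi^\alpha_i&\psi_\alpha&\bar\psi_\alpha
\end{array}
\]
with $i=1,2$ and $\alpha=1,\dots,4$. Here $q,\bar q$ are the null combinations of $X_1,\dots,X_4$. In the notation of \cite{GM}, $\chi$ is the pair $(\bar\eta,\bar\zeta)$, and $\psi,\bar\psi$ are the null components of $\psi_\mu$. Let $W_j$ be the space of supercharges which change the spin by $j$. Then $W_0$ is spanned by $Q^\alpha$, $^\star Q^\alpha$, and each of $W_{\pm1}$ by four vector supercharges. We call a construction {\it equivariant} if it respects $SL(4)\times SL(2)$, spin and dimension. The $\star$ operation of \cite{GM} belongs to $SL(4)\times SL(2)$: it combines opposite quarter turns of $\partial_\mu+A_\mu$ and $V_\mu$ with a central element of $SL(4)$.

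\begin{theorem}
For every $\cal G$ and every $D\le10$ the twelve--dimensional space $W=W_0\oplus W_1$ has an equivariant finite off--shell realization, with $3+12(2^{12}-1)$ adjoint auxiliary fields. For $\ve\in W_0$ one has $\omega'=0$, so that in $D=2$ the algebra (\ref{hodge}) holds exactly. For $W_0$ alone there is such a realization with polynomial transformations.
\end{theorem}

\begin{theorem}
If $\cal G$ is non--abelian and $W$ has a finite off--shell realization, then $\dim W\le12$.
\end{theorem}

Even the statement about $W_0$ needs a proof, because the rules of \cite{GM} do not close on the auxiliary field $E^\mu_{\alpha\beta}$ used there. Indeed, they produce in $(Q^1)^2E^\mu_{12}$ a non--zero multiple of $\epsilon^{\mu\nu}([M_{23},E_\nu^{13}]+[M_{24},E_\nu^{14}])$ and no other term containing $E$.

To prove Theorem 1 we regard the fields as letters generating a free Lie superalgebra. Transformations are derivations. Actions are {\it cyclic words}, i.e., sums of symbols $\langle f,g\rangle$ subject to graded symmetry and invariance. Inner derivations annihilate cyclic words, and a cyclic word linear in a letter $x$ is uniquely of the form $\langle x,f\rangle$. Every Lie word other than a bare letter $X_m$ is a covariant local expression. The Euler--Lagrange derivatives of a functional are obtained from its cyclic word by polarization, so a vanishing cyclic word gives a total derivative. Hence it suffices to work with words, provided no bare $X_m$ occurs in the final variations.

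First we introduce the usual auxiliary triplet of the six--dimensional vector multiplet \cite{HSiT}. Write
\[
({\cal D}_1,{\cal D}_2,{\cal D}_3)=(F_{12}+F_{34},\ F_{13}+F_{42},\ F_{14}+F_{23}),\qquad
{\cal D}_k=\tfrac12\eta_k^{mn}F_{mn},
\]
and put $\tau_k=\frac14\eta_k^{mn}\Gamma_{mn}$. The $\tau_k$ generate $SL(2)$ and vanish on $(\bar4,1,2)$. Let $H_k$ be bosons of dimension 2 and spin 0, and put $H'_k=H_k-{\cal D}_k$. The action $\hat S=S_{\rm YM}-\frac12\langle H'_k,H'_k\rangle$ is invariant under
\begin{equation}
\label{hatQ}
\hat QX_m=Q_0X_m,\qquad \hat Q\Psi=Q_0\Psi-\tau_k\ve\,H'_k,\qquad
\hat QH'_k=-(\tau_k\ve)\cdot{\cal E}.
\end{equation}
From $(\tau_k\ve)\Gamma_m\Psi+\ve\Gamma_m\tau_k\Psi=\eta_k^{mn}\ve\Gamma_n\Psi$ one gets
\begin{equation}
\label{QH}
\hat QH_k=\ve\Gamma_m\tau_k[X_m,\Psi].
\end{equation}

Divide the letters into $\phi=(X_a,\chi,H,q,\psi)$ and $b_A=(\bar q_i,\bar\psi_\alpha)$. By the Jacobi identity, the quartic potential of $X_1,\dots,X_4$ equals $\frac12\langle{\cal D}_k,{\cal D}_k\rangle$. By spin conservation it is the only term of $S_{\rm YM}$ which is non--linear in $b$, and it cancels in $\hat S$. Therefore
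\begin{equation}
\label{split}
\hat S=S_0(\phi)+\langle b_A,E^A(\phi)\rangle .
\end{equation}
With $SL(4)$ contractions understood and $b$ suitably normalized, the six constraints are
\begin{align}
\label{E}
E^i&=[X_a,[X_a,q^i]]+c_1[H_k,(\sigma_kq)^i]+c_2[\chi,\psi]^i,\nonumber\\
E^\alpha&=[X_a,(\gamma_a\psi)^\alpha]+c_3[\chi^\alpha_i,q^i].
\end{align}
Here $\sigma_k$ are the Pauli matrices, $\gamma_a$ are the Weyl matrices of $Spin(6)$, and the $c_j$ are non--zero constants. The constraints have spin 1 and dimensions 3 and $5/2$. Let $J_0\subset\Lie(\phi)$ be the ideal which they generate, and put $\fF_0=\Lie(\phi)/J_0$.

\begin{lemma}
For $\ve\in W_0\oplus W_1$, $\hat Q$ preserves $\Lie(\phi)$ and $J_0$, and $\hat Q^2=\ad\omega$ on $\fF_0$.
\end{lemma}

\begin{proof}
As $\hat Q$ does not lower the spin, no $b$ occurs in $\omega$, in $\hat QX_a$, $\hat Qq$, $\hat Q\psi$, or in (\ref{QH}). In $Q_0\chi$ it occurs only through ${\cal D}_k$, which (\ref{hatQ}) replaces by $H_k$. So $\Lie(\phi)$ is preserved. The part of $\hat Q\hat S=0$ linear in $b$ then gives $\hat QE^A\in J_0$.

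The derivation $\Delta=\hat Q^2-\ad\omega$ commutes with $\hat Q$. It kills $X_a$, since $\Gamma_a\tau_k$ is antisymmetric. It kills $q$, since $\hat Qq$ contains only $\psi$, whose variation is unchanged. By (\ref{onshell}) and (\ref{hatQ}), $\Delta\chi$ and $\Delta\psi$ are constant combinations of the components of $\cal E$ of spin 0 and 1. The eight components of spin 0 contain the eight independent words $[q^i,\bar\psi_\alpha]$, so they cannot occur in an element of $\Lie(\phi)$. Those of spin 1 are the $E^\alpha$. Finally, $\tau_k\ve\,\Delta H_k=-\hat Q\Delta\chi\in J_0$, and the three spinors $\tau_k\ve$ are independent for generic $\ve$. Hence $\Delta H_k\in J_0$ (for this last step compare \cite{HG}).
\end{proof}

\heading{3. Relaxation of the constraints}

Let $W=W_0\oplus W_1$. By Lemma 1 and $\hat Q\omega=0$, the space $\fL_0=W\oplus\fF_0$ is a Lie superalgebra, with odd generators $\nabla(\ve)$ and brackets
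\[
[\nabla(\ve),f]=\hat Qf,\qquad[\nabla(\ve),\nabla(\ve)]=2\omega .
\]
We shall extend it to a Lie superalgebra $W\oplus\fF$ in which $\fF$ is {\it free} on finitely many letters. These letters then form an off--shell multiplet.

Let $U$ and $U_0$ be the enveloping algebras of $\fL_0$ and $\fF_0$, and let $E$ be the span of the $E^A$. We use the following result of Anick \cite{An}. If the leading words of the homogeneous relations of a positively graded algebra neither overlap nor contain one another, then the complex
\begin{equation}
\label{anick}
0\to U_0\otimes E\to U_0\otimes{\rm span}(\phi)\to U_0\to\mathbb C\to0
\end{equation}
defined by its presentation is exact. Order words by dimension and then lexicographically, with $H_3>H_2>H_1>\chi_1>\chi_2>X_a>\psi>q$. The leading words of (\ref{E}) are $H_3q^i$ and $\chi^\alpha_1q^1$. They are distinct words of length two, and no last letter is also a first letter. So (\ref{anick}) is exact. Its first map factors through the surjection $U_0\otimes E\to J_0/[J_0,J_0]$. Consequently
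\begin{equation}
\label{cd}
H^3(\fF_0,\,\cdot\,)=0,\qquad J_0/[J_0,J_0]\cong U_0\otimes E .
\end{equation}

For $I\subset\{1,\dots,12\}$ let $\nabla_I$ be the antisymmetrized product of the corresponding basis elements of $W$; the full set is denoted by ``top''. The $\nabla_I$ form a $U_0$--basis of $U$. The coefficient of $\nabla_{\rm top}$ defines a $U_0$--bimodule map $\pi:U\to U_0$. One has $\pi(\nabla_I\nabla_J)=0$ for $|I|+|J|<12$, and $\pi(\nabla_I\nabla_J)=\pm\delta_{J,I^c}$ for $|I|+|J|=12$. By this triangularity, $\pi$ identifies $U\otimes P$ with $\Hom_{U_0}(U,U_0\otimes P)$ for any vector space $P$ (cf.\ \cite{BF}). Shapiro's lemma now says that restriction followed by $\pi$ is an isomorphism
\begin{equation}
\label{shapiro}
H^n(\fL_0,U\otimes P)\cong H^n(\fF_0,U_0\otimes P).
\end{equation}
In particular, $H^3(\fL_0,\cdot)$ vanishes on projective modules.

Let $N_1$ be the free $U$--module on six generators $K^A$, where $\nabla_{\rm top}K^A$ has the quantum numbers of $E^A$. One may think of $K^A$ as an unconstrained superfield. Let $N_n$ be the part of degree $n$ of the free Lie superalgebra on the vector space $N_1$. It is a direct summand of the free module $N_1^{\otimes n}$, hence projective. Put $\fN^n=\prod_{k\ge n}N_k$ and $\fN=\fN^1$, the product being taken in each dimension separately. Through (\ref{cd}) and (\ref{shapiro}), the extension $\Lie(\phi)/[J_0,J_0]$ of $\fF_0$ defines a class in $H^2(\fL_0,N_1)$. Let $\rho_1$ be a cocycle representing it.

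\begin{lemma}
There is an equivariant extension $0\to\fN\to\fL\to\fL_0\to0$ whose reduction modulo $\fN^2$ is given by $\rho_1$.
\end{lemma}

\begin{proof}
On $\fL_0\oplus\fN$ keep the bracket of $\fN$, and put $[x,x']=[x,x']_0+\rho(x,x')$ and $[x,n]=x\cdot n+a(x)n$, where $a(x)$ is a derivation of $\fN$. Let $d$ be the Chevalley--Eilenberg differential of $\fL_0$. The Jacobi identities are \cite{AMR}
\[
{\cal A}\equiv da+\tfrac12[a,a]-\ad\rho=0,\qquad{\cal B}\equiv d\rho+a\rho=0 .
\]
We seek $\rho=\sum_{n\ge1}\rho_n$ and $a=\sum_{n\ge1}a_n$, with values in $N_n$ and $\Hom(N_1,N_{n+1})$, respectively. The equations of order $n$ read
\begin{equation}
\label{rec}
d\rho_n=-\sum_{k=1}^{n-1}a_k\rho_{n-k},\qquad
da_n=\ad\rho_n-\tfrac12\sum_{k=1}^{n-1}[a_k,a_{n-k}].
\end{equation}
For arbitrary $a,\rho$ one has the Bianchi identities $d{\cal B}+a{\cal B}={\cal A}\rho$ and $d{\cal A}+[a,{\cal A}]=-\ad{\cal B}$. They show that each right--hand side in (\ref{rec}) is closed once the preceding equations hold. The first equation is then solvable because $H^3(\fL_0,N_n)=0$. The second is solvable because
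\[
H^2(\fL_0,\Hom(N_1,N_{n+1}))={\rm Ext}^2_U(N_1,N_{n+1})=0,
\]
the module $N_1$ being free. The symmetry group is reductive and acts locally finitely on $\fL_0$ and $N_n$. So these choices, like all later ones, can be made equivariant by averaging.
\end{proof}

Next we lift $\nabla(\ve)$ and $\phi$ to $\fL$, keeping their names. The spin 0 part of $\fL_0$ is $\fL_V=W_0\oplus\Lie(X_a,\chi,H)$, because the relations have spin 1. Its second summand is free. The analogue of (\ref{shapiro}) therefore gives $H^2(\fL_V,\cdot)=0$ on projective modules. The $N_n$ remain projective over $\fL_V$, so the extension splits over $\fL_V$, order by order. We take the lifts of spin 0 from such a splitting, and choose any equivariant lifts for the rest.

Let $\fF\subset\fL$ be the preimage of $\fF_0$. On $\fF$ define $Q=\ad\nabla(\ve)$. Then
\begin{equation}
\label{closure}
Q^2=\ad(\omega+\omega'),\qquad \omega'\in\fN,\qquad Q\phi-\hat Q\phi\in\fN,
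\end{equation}
and $\omega'=0$ for $\ve\in W_0$. Put $K^A_I=\nabla_I\cdot K^A$, using the adjoint action in $\fL$. Let $y$ denote the $6(2^{12}-1)$ components $K^A_I$ with $I\ne{\rm top}$.

\begin{lemma}
The elements of $\fF$ of a given dimension are exactly the formal Lie series of that dimension in the independent letters $\phi,y$. Moreover,
\begin{equation}
\label{top}
E^A(\phi)\equiv K^A_{\rm top}\pmod{U_0\cdot y+\fN^2}.
\end{equation}
\end{lemma}

\begin{proof}
By the choice of $\rho_1$, pushing out $\fF/\fN^2$ along $\pi$ gives $\Lie(\phi)/[J_0,J_0]$. In the latter algebra the letters $\phi$ have unique homogeneous lifts, since their dimensions are below $5/2$. This proves (\ref{top}). Hence the $E^A(\phi)$ and the $y$ form a $U_0$--basis of $N_1$.

Let $J\subset\Lie(\phi,y)$ be the ideal generated by these elements, and $J^n$ its lower central series. The natural map $\Lie(\phi,y)\to\fF$ sends $J$ to $\fN$ and induces the identity of $\fF_0$. It sends a set of $U_0$--generators of $J/J^2$ to a basis of $N_1$, so $J/J^2\cong N_1$. Bracketing then gives maps $N_n\to J^n/J^{n+1}\to N_n$, of which the first is onto and the composite is the identity. Thus $\fF$ is the $J$--adic completion of $\Lie(\phi,y)$ in each dimension. Since all $\phi$ have positive dimension, a word of fixed dimension is long only if it contains many letters $y$. So this completion agrees with the one by word length, and with the one by degree in $y$.
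\end{proof}

By Lemma 3 and (\ref{closure}), the finitely many fields $\phi,y$ carry all twelve supersymmetries off--shell. The former constraints have become top components of the superfields $K^A$.

\heading{4. Invariant action with twelve off--shell supercharges}

We want to impose $K^A=0$ by Lagrange multipliers. Before that, $S_0$ must be completed to an invariant of the relaxed multiplet. For this we need two elementary properties of (\ref{E}).

\begin{lemma}
(a) Adjoin to $\phi$ letters $e^A$ with the dimension of $E^A$ and the opposite statistics, and let $\delta e^A=E^A$, $\delta\phi=0$. Every $\delta$--closed cyclic word of degree $j\ge1$ in $e$ and of dimension $4+(j+1)/2$ is $\delta$--exact.

(b) If $\xi_i,\xi_\alpha\in\Lie(\phi,b)$ have dimensions $3/2$ and $2$, and $\langle\xi_A,E^A\rangle=0$, then $\xi_A=0$.
\end{lemma}

\begin{proof}
Recall that the centralizer of an even letter in a free Lie superalgebra consists of its multiples.

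(a) For $j\ge3$ there are no such words, as $5j/2>4+(j+1)/2$. For $j=2$ there are only the $\langle e^\alpha,e^i\rangle$, on whose span $\delta$ is injective.

For $j=1$ we have $\langle\xi_A,E^A\rangle=0$, with $\xi_i$ of dimension 2 and $\xi_\alpha$ of dimension $5/2$. The $\xi_\alpha$ cannot contain $H$, while $\xi_i=c_i^kH_k+$ brackets of two bosons. The terms quadratic in $H$ give $c^k\sigma_l=c^l\sigma_k$ for the row vectors $c^k$. Hence $c^k=c^1\sigma_k\sigma_1$ and $c^1(\sigma_2\sigma_1\sigma_3-\sigma_3\sigma_1\sigma_2)=-2ic^1=0$. The terms linear in $H$ now give $[\xi_i,(\sigma_kq)^i]=0$. So $[\xi_1,q^2]=[\xi_2,q^1]=0$, and $\xi_i=0$.

Both $\xi_\alpha$ and $E^\alpha$ lie in the span $P$ of the brackets $[x,f]$, with $x$ a boson of dimension 1 and $f$ a fermion. The multilinear cyclic words in four distinct letters have the basis $\langle[x,f],[x',f']\rangle$, $\langle[x,f'],[x',f]\rangle$. Therefore $\langle\cdot,\cdot\rangle$ embeds $\Lambda^2P$ into the cyclic words, and $\xi_\alpha\wedge E^\alpha=0$. By Cartan's lemma, $\xi_\alpha=m_{\alpha\beta}E^\beta$ with $m$ symmetric. The cycle is then $\frac12\delta\,m_{\alpha\beta}\langle e^\alpha,e^\beta\rangle$.

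(b) Here $\xi_i$ is linear in the fermions, and $\xi_\alpha=c_\alpha^kH_k+$ brackets of two bosons. The terms containing both $H$ and $X_a$ force $c_\alpha^k=0$. The remaining terms with $H$ give $\xi_i=0$, as above. The coefficient of $\chi$ then gives $[\xi_\alpha,q^i]=0$, so $\xi_\alpha=0$.
\end{proof}

By {\it adjoining a superfield} $Z$ we mean adding one free generator $Z$ to $\fL$. This adds to $\fF$ the $2^{12}$ independent letters $Z_I=\nabla_I\cdot Z$. Their variations are obtained by reordering $\nabla(\ve)\nabla_I$, and $Q^2=\ad(\omega+\omega')$ continues to hold. In particular, the twelve supercharges anticommute on cyclic words.

Adjoin superfields $K^{*A}$ with the dimension of $K^A$ and the opposite statistics. Let $\delta$ be the odd derivation with $\delta K^{*A}=K^A$ and $\delta\fL=0$. It anticommutes with $Q$. Let ${\cal C}_j$ be the span of the homogeneous formal series of cyclic words of degree $j$ in $K^*$.

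The $K^A_I$ generate $\fN$ as a closed ideal of $\fF$. Hence $E^A(\phi)=\delta e^A$ for some $e^A$ linear in $K^*$. Also $y=\delta y^*$, with $y^*=\pm K^*_I$. By (\ref{top}), the passage from the $K^*_I$ to $(e,y^*)$ is an invertible change of letters. The derivation $y\mapsto y^*$ has as its anticommutator with $\delta$ the number of letters $y,y^*$. So the $\delta$--homology of $\cal C$ is that of the complex in Lemma 4(a).

The part of $\hat Q\hat S=0$ without $b$, together with (\ref{closure}), shows that $QS_0\in\delta{\cal C}_1$. We can therefore start a descent
\begin{equation}
\label{descent}
\beta_0=S_0,\qquad Q\beta_j+\delta\beta_{j+1}=0,
\end{equation}
where $\beta_j\in{\cal C}_j$ is a polynomial of degree $j$ in $\ve$. It continues for all $j\ge1$. Indeed, $Q\beta_j$ is $\delta$--closed because $Q^2\beta_{j-1}=0$, and it has dimension $4+(j+1)/2$. So it is exact by Lemma 4(a).

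\begin{lemma}
There is an equivariant $\gamma_1\in{\cal C}_1$, independent of $\ve$, with $Q(S_0-\delta\gamma_1)=0$.
\end{lemma}

\begin{proof}
We first construct, on polynomials in $\ve$ with values in ${\cal C}_j$, $j\ge1$, an operator $\kappa$ which does not lower the word length and satisfies $Q\kappa+\kappa Q=1$ in positive degree in $\ve$.

Adjoin a copy $K'$ of $K^*$, and let ${\cal C}'$ consist of the series linear in $K'$ and of degree $j-1$ in $K^*$. We have
\[
Q_I\langle K'^A,f_A\rangle=\langle K'^A_I,f_A\rangle+\hbox{terms with smaller }I .
\]
Thus ${\cal C}'$ is a free module over the exterior algebra $\Lambda W$, generated by the $\langle K'^A,f_A\rangle$. This identification respects the filtration by word length in both directions. On $\Lambda W\otimes\mathbb C[\ve]$ the operator $Q$ is the Koszul differential, which is exact in positive degree in $\ve$. This gives $\kappa$ on ${\cal C}'$. Polarization ${\cal C}_j\to{\cal C}'$ and the substitution $K'=K^*$ commute with $Q$, and their composite is multiplication by $j$. This gives $\kappa$ on ${\cal C}_j$.

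For $j\ge1$ put
\begin{equation}
\label{gamma}
\gamma_j=\sum_{n\ge0}\kappa(-\delta\kappa)^n\beta_{j+n}.
\end{equation}
The sum converges, since the words in $\beta_{j+n}$ have length at least $j+n$. It satisfies $\gamma_j=\kappa(\beta_j-\delta\gamma_{j+1})$. By (\ref{descent}), the remainders $r_j=\beta_j-\delta\gamma_{j+1}-Q\gamma_j$ obey
\[
r_j=\kappa Q(\beta_j-\delta\gamma_{j+1})=-\kappa\delta r_{j+1}.
\]
Iteration shows that $r_j$ contains no word of any finite length, so $r_j=0$. Hence $Q(S_0-\delta\gamma_1)=-\delta\beta_1+\delta(\beta_1-\delta\gamma_2)=0$.
\end{proof}

The expression $\delta\gamma_1$ contains only $\phi$ and $y$, and the letters $K^*$ are now discarded. We adjoin multiplier superfields $B_A$ instead and define
\begin{equation}
\label{action}
S=S_0-\delta\gamma_1+Q_{\rm top}\langle B_A,K^A\rangle .
\end{equation}
The last term is invariant because the supercharges anticommute on cyclic words. So $QS=0$, and the algebra closes off--shell on all fields $\phi,y,B_{A,I}$.

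It remains to recognize (\ref{action}) as SYM. By the Leibniz rule, the last term is $\sum_I\pm\langle B_{A,I^c},K^A_I\rangle$. Therefore
\[
S=S_0+\delta\sum_I\langle\tilde B_A^I,K_I^{*A}\rangle,
\]
where $\tilde B_A^I$ is $\pm B_{A,I^c}$ shifted by a series in $\phi,y$. Express $K^*_I$ through $(e,y^*)$ and call the resulting coefficients, up to sign, $b_A$ and $\bar y$. This is an invertible affine change of the multipliers, and $b_A$ has the quantum numbers of $(\bar q_i,\bar\psi_\alpha)$. By (\ref{split}), the action becomes
\begin{equation}
\label{final}
S=S_0+\langle b_A,E^A\rangle+\langle\bar y,y\rangle
=S_{\rm YM}-\tfrac12\langle H'_k,H'_k\rangle+\langle\bar y,y\rangle .
\end{equation}
It has the required form, with $u=(H',y,\bar y)$.

Let us check (ii) and (iii). At $y=0$ the ideal $\fN$ reduces to $J_0$, which begins with the $SL(2)$ singlets $E^\alpha$ of dimension $5/2$ and spin 1. Hence $\omega'$ vanishes there. So does $Q\phi-\hat Q\phi$: only the variation of $H_k$ has high enough dimension, and its part of spin 1 is a triplet. Now put $y=\bar y=0$ in $QS=0$ and subtract $\hat Q\hat S=0$. This gives $\langle Qb_A-\hat Qb_A,E^A\rangle=0$, so $Qb=\hat Qb$ at $y=\bar y=0$, by Lemma 4(b). At $H'=0$ we recover (\ref{ym}).

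A bare $X_m$ could occur only in the variation of a letter of dimension $1/2$, that is, of some $y$. It would contribute to $QS$ a term $\langle\bar y,X_m\rangle$ which nothing in (\ref{final}) can cancel. So all variations are gauge covariant. All letters other than $y$ have positive dimension, so each order in $y$ is a differential polynomial. In particular, only finitely many terms contain a given number of fields.

The same construction applies to $W_0$, with 8 in place of 12. In that case $Q$ preserves the spin, all $y$ have spin 1, and all $b,\bar y$ have spin $-1$. The variations of $\phi,y$ contain only $\phi,y$, so they are at most linear in $y$. The variations of $b,\bar y$ are at most linear in $b,\bar y$, so they contain no $y$. Thus all series terminate. This completes the proof of Theorem 1.

\heading{5. Absence of a thirteenth off--shell supercharge}

Suppose that $\cal G$ is non--abelian and that a space $W$ of dimension at least 13 has a finite off--shell realization. Passing to a subspace, we may assume $\dim W=13$. We restrict everything to constant fields. We shall show that the pure spinor variety ${\cal Y}=\{v_m=0\}\subset\mathbb P^{15}$ meets $\mathbb P(W)$ only with even multiplicities, which is impossible.

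We use the following known facts. The variety $\cal Y$ is the orthogonal Grassmannian $OG(5,10)$. It is smooth of dimension 10, contains a linear $\mathbb P^4$, and has Betti numbers $b_2=b_4=1$. The $v_m$ generate its prime ideal in $R=\mathbb C[\ve]$. Its coordinate ring is Cohen--Macaulay, with the free resolution \cite{CR,Mo}
\begin{equation}
\label{res}
0\to R\xrightarrow{\ v\ }R^{10}\xrightarrow{\Gamma\ve}R^{16}\xrightarrow{\ T\ }R^{16}\xrightarrow{\ve\Gamma}R^{10}\xrightarrow{\ v\ }R,
\end{equation}
where $T$ is the matrix in (\ref{onshell}).

\begin{lemma}
The three linear forms defining $W$ are a regular sequence in $R/(v)$, and some component $Z$ of ${\cal Y}\cap\mathbb P(W)$ has odd multiplicity $m_Z$.
\end{lemma}

\begin{proof}
Let $h$ be the hyperplane class. Suppose that the quotient by the first $j-1$ forms is a Cohen--Macaulay domain. The $j$-th form is non--zero in it, hence regular, and it cuts out a Cohen--Macaulay scheme of class $h^j$. For $j\le2$ the class of each component is a positive multiple of $h^j$, since $b_{2j}=1$. The multiple is an integer, since $h^j\cdot[\mathbb P^j]=1$. So there is only one component, of multiplicity one, and the quotient is again a domain. For $j=3$ we obtain $\sum_Zm_Z\,[Z]\cdot[\mathbb P^3]=1$, so some $m_Z$ is odd.
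\end{proof}

Choose a root $\alpha$ and a Cartan element $t$ with $\alpha(t)=1$. For $p\in\mathbb C^{10}$ consider the critical point $X_m=p_mt$, $\Psi=u=0$. The variations of $X$ and $\Psi$ vanish there by (ii). Differentiating $QS=0$ with respect to $u$ shows that $Qu$ vanishes as well.

Linearize $Q$ at this point, and restrict it to the fluctuations $x=(X,\Psi,u)$ of weight $\alpha$. This gives an odd matrix $L(\ve,p)$, polynomial in $\ve$ and $p$. Regard $p$ also as the fluctuation $(p,0,0)$. It is tangent to the gauge orbit, so $Lp=0$. Let $\lambda(x)$ be the linearization of $\omega+\omega'$. Then (iii) gives
\[
L^2x=(v\cdot p)\,x-\lambda(x)\,p,\qquad\lambda(p)=v\cdot p .
\]
Comparing $L\,L^2$ with $L^2L$ yields $\lambda L=0$. We add a ghost component $c$ and obtain
\begin{equation}
\label{cliff}
\tilde L(c,x)=(\lambda(x),\,Lx+c\,p),\qquad\tilde L^2=v\cdot p .
\end{equation}

Let $\cal O$ be the local ring of $W$ at the generic point of the cone over $Z$. It is regular of dimension 5, and ${\cal O}/(v)$ has length $m_Z$. At $p=0$ the matrix $\tilde L$ is the differential of a $\mathbb Z_2$--graded complex $C_+$ of free $\cal O$--modules of finite rank. Differentiating (\ref{cliff}) with respect to $p_m$ shows that $v_m$ annihilates its homology, which therefore has finite length. The weight $-\alpha$ gives a complex $C_-$. At $p=0$ the linearization commutes with $\cal G$, so the Weyl reflection gives $C_-\cong C_+$.

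Next we use the invariance of the quadratic action. At $p=0$ this action is just the pairing between the spaces ${\cal U}_\pm$ of auxiliary fields of weight $\pm\alpha$. Its invariance means that the linearized $Qu$ depends only on $u$, and that the resulting complexes ${\cal U}_+$ and ${\cal U}_-$ are dual to each other. Hence $C_\pm$ is the cone of a chain map
\[
f_\pm:{\cal U}_\pm\to{\cal P},\qquad
{\cal P}=\bigl({\cal O}^{16}\xrightarrow{\ve\Gamma}{\cal O}^{10}\xrightarrow{\ v\ }{\cal O}\bigr),
\]
where the three terms of $\cal P$ correspond to $\Psi$, $X$ and $c$. Parity shifts will play no role.

Let $n_\pm$ be the block $u\to\Psi$ of $L$ in weight $\pm\alpha$. For general $p$, the terms $u_-\Psi_+$ in the variation of the quadratic action show that the block $\Psi\to u$ in weight $\alpha$ is $-n_-^{\sf T}p_m\Gamma_m$. Here the transpose is taken with the auxiliary pairing. By (\ref{onshell}), the block $\Psi\to\Psi$ of $L^2$ then gives $(T-n_+n_-^{\sf T})\,p_m\Gamma_m=0$. Since $p_m\Gamma_m$ is generically invertible,
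\begin{equation}
\label{factor}
n_+n_-^{\sf T}=T
\end{equation}
for all $p$, including $p=0$. This is the factorization condition of \cite{Be,HG}.

For a complex $C$ with homology of finite length, let $\ell(C)$ be the total length of the homology modulo 2. It is additive in exact triangles. Furthermore, $\ell(C^\vee)=\ell(C)$ for our complexes. Indeed, on modules of finite length ${\rm Ext}^j(\cdot,{\cal O})$ vanishes for $j\ne5$ and preserves the length for $j=5$. A finite injective resolution of $\cal O$ therefore gives $H(C^\vee)\cong{\rm Ext}^5(H(C),{\cal O})$.

Let $C$ be the cone of the composite
\[
{\cal P}^\vee\xrightarrow{\ f_-^{\sf T}\ }{\cal U}_-^\vee\cong{\cal U}_+\xrightarrow{\ f_+\ }{\cal P}.
\]
The cones of the two maps and of their composite form an exact triangle. Hence
\begin{equation}
\label{even}
\ell(C)=\ell(C_-^\vee)+\ell(C_+)=0 .
\end{equation}

On the other hand, $C={\cal P}^\vee\oplus{\cal P}$ has the six terms of (\ref{res}), to which we assign the degrees $5,\dots,0$. Every block of its differential lowers this degree. By (\ref{factor}), the blocks which lower it by exactly one are, up to signs, the maps of (\ref{res}) restricted to $W$. By the first part of Lemma 6, the homology of that restricted complex is ${\cal O}/(v)$, in degree 0. The spectral sequence of the degree filtration thus degenerates, and $H(C)$ has length $m_Z$. This number is odd, contrary to (\ref{even}). Theorem 2 is proved.

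We close with two remarks. The space $W_0\oplus W_1$ escapes the obstruction because its four defining equations are not a regular sequence on $\cal Y$. Its pure spinors are the pairs $(z^is_\alpha,\mu^\alpha)$ with $\mu^\alpha s_\alpha=0$, and they form a projective variety of dimension 7 instead of the expected 6. We have not tried to minimize the number of auxiliary fields, and we do not know whether the series for all twelve supercharges can be made to terminate, as they do for the eight scalar ones.

\end{document}
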